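# Universality of the walk and spectral dimensions of random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that simple random walk on the uniform infinite planar quadrangulation (UIPQ) travels distance $t^{1/4+o(1)}$ in $t$ steps, which is the exponent conjectured by Benjamini and Curien. The spectral dimension is $2$ and the resistance exponent is $0$. The same holds for every regular critical Boltzmann map, including uniform $p$-angulations for all $p\ge3$. On the finite maps of size $n$, the mixing and cover times are $n^{1+o(1)}$. No mating-of-trees encoding of the maps is used.

## 1. Introduction

Fix nonnegative weights $(q_j)_{j\ge1}$, with $q_j>0$ for some $j\ge3$, and give a planar map the weight $\prod_f q_{\deg f}$, a product over its faces. We assume that the weights are *regular critical* [Mi, St]; the properties we use are listed in §2.1. This class contains uniform $p$-angulations for every $p\ge3$, even or odd.

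Let $M_n$ be a rooted map with $n+1$ vertices, chosen proportionally to its weight, for those $n$ where this makes sense. These maps converge locally to an infinite map $M_\infty$ [St], with root vertex $\rho$. For quadrangulations, $M_\infty$ is the UIPQ.

Write $B(x,r)$ for a closed ball, $\operatorname{vol}(x,r)$ for the sum of its degrees, and $R$ for effective resistance. Let $(X_t)$ be simple random walk from $\rho$, with transition probabilities $p_t$.

**Theorem 1.** Almost surely, in $M_\infty$,
$$\operatorname{vol}(\rho,r)=r^{4+o(1)},\quad R\big(B(\rho,r)\leftrightarrow B(\rho,2r)^c\big)=r^{o(1)},\quad R\big(\rho\leftrightarrow B(\rho,r)^c\big)=r^{o(1)}, \tag{1}$$
the exit time of $B(\rho,r)$ is $r^{4+o(1)}$, and
$$\max_{j\le t}\operatorname{dist}(\rho,X_j)=t^{1/4+o(1)},\qquad p_{2t}(\rho,\rho)=t^{-1+o(1)}. \tag{2}$$
Moreover, $\log\operatorname{dist}(\rho,X_t)/\log t\to1/4$ in probability.

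This follows from estimates on finite maps that hold at all locations and scales at once.

**Theorem 2.** Fix $\delta,A>0$. With probability $1-O(n^{-A})$, for all vertices $x,y$ of $M_n$ and all $1\le r\le\operatorname{diam}M_n$,
$$n^{-\delta}r^4\le\operatorname{vol}(x,r)\le n^\delta r^4,\qquad R\big(B(x,r)\leftrightarrow B(x,2r)^c\big)\ge n^{-\delta},\qquad R(x\leftrightarrow y)\le n^\delta .$$

**Corollary 3.** With probability $1-O(n^{-A})$, the relaxation, mixing (total variation or uniform), maximal hitting and cover times of lazy random walk on $M_n$ lie in $[n^{1-\delta},n^{1+\delta}]$. The positive eigenvalues $\lambda_1\le\dots\le\lambda_n$ of the normalized Laplacian satisfy $n^{-\delta}\le n\lambda_j/j\le n^\delta$.

### Previous results

Benjamini and Curien [BC] bounded the displacement exponent on the UIPQ by $1/3$ and conjectured the value $1/4$. Curien and Marzouk [CM] improved the bound slightly. Lee [L2] showed that the spectral dimension is at most $2$. Stephenson [St] proved that $M_\infty$ is recurrent. The volume exponent $4$ is classical for the standard models. For finite quadrangulations, Lehéricy [Leh] gave an upper bound on the mixing time with exponent $3/2$.

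Gwynne and Miller [GM1] and Gwynne and Hutchcroft [GH] found the walk and spectral dimensions for the uniform infinite loopless triangulation and other maps with mating-of-trees encodings. Gwynne and Miller leave the UIPQ and other $p$-angulations open for lack of such an encoding. Lee [L1] reduced (2) to (1) for unimodular random graphs, and lists the resistance exponent and walk dimension of the UIPQ as open.

Preprints from 2026 obtain finer, conformal scaling limits for particular models with mating-of-trees encodings. These are tree-weighted maps [H, HY], simple triangulations [HWWM], and Fortuin–Kasteleyn maps, including uniform maps [O1]. Convergence to Liouville Brownian motion is announced for FK–Ising and tree-weighted maps [O2].

To my knowledge, the walk and resistance statements above are new for the UIPQ, for all $p$-angulations with $p\ge4$, and for general Boltzmann weights. We do not identify the subpolynomial corrections or the scaling limit of the walk.

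### Method

We couple a map of size $n$ with the Brownian sphere, accurately down to regions of volume $m\approx n^{1-1/800}$ (§3). The Liouville quantum gravity (LQG) embedding of the sphere provides cut-off functions of energy $n^{o(1)}$ at this resolution (§4).

Below this resolution the coupling gives no information. There we cut the map along geodesics into pieces of size at most $2m$, which are essentially smaller copies of the same model. The seams are one-dimensional and cost little energy. So a bound $n^\alpha$ on the capacities of all annuli improves itself to $m^\alpha$, and iteration drives $\alpha$ to $0$ (§5). Planar duality then bounds resistances from above (§6).

Comparing maps through strong couplings is an idea from [GHS]. The iteration is modelled on the submultiplicativity of combinatorial modulus, as in [BK].

### Notation

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. We write $X\prec Y$, or $Y\succ X$, if for every $\delta>0$, w.o.p., $X\le n^\delta Y$ **simultaneously for all values of the free parameters** (vertices, radii, and so on). The symbol $O_\prec(Y)$ denotes a quantity whose absolute value is $\prec Y$. We write $\operatorname{osc}(f,U)=\sup_U f-\inf_U f$. A set is *$r$-separated* if its points are at mutual distances greater than $r$.

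For a function $f$ on a discrete or continuous circle, put
$$d_f(x,y)=f(x)+f(y)-2\max\Big(\min_{[x,y]}f,\ \min_{[y,x]}f\Big).$$
Then $|d_f-d_g|\le4\|f-g\|_\infty$. Distance along the circle is written $|x-y|$.

## 2. Mobiles and volume estimates

### 2.1 The encoding

We recall the bijection of [BDG]; see also [Mi, St]. A *mobile* is a plane tree in which black vertices alternate with labelled vertices. A labelled vertex is either *white*, with an integer label, or a *flag*, with degree two and a label in $\mathbb Z+\frac12$. The root is a white corner with label $0$. Consecutive neighbours $x,y$ of a black vertex, in contour order, satisfy
$$\ell(y)-\ell(x)\ge-\tfrac12\big(\mathbf 1_{x\text{ white}}+\mathbf 1_{y\text{ white}}\big).$$
This rule is preserved if we reflect the tree and negate the labels.

Now round the flag labels up, and let "corner" mean a corner of a labelled vertex. Each corner *emits* an edge to the next corner, in cyclic contour order, with a smaller label; that label is smaller by exactly one. Corners of minimal label emit edges to an extra vertex $v_*$. These edges form a planar map $G$ in which flags have degree two. Suppressing the flags gives a map $M$.

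This is a bijection from nontrivial mobiles to maps with a marked vertex $v_*$ and a marked edge whose ends are at different distances from $v_*$. The root of the mobile is the farther end. A black vertex of degree $j$ corresponds to a face of $G$ of degree $2j$, incident to its neighbours.

Until §7, $d$ and $B$ refer to $G$ unless stated otherwise. On $V(M)$ we have $d_M\le d\le2d_M$. Let $d^\circ$ be $d_f$ for the label function $f$ on the circle of corners. The standard distance properties are
$$d(v_*,x)=\ell(x)-\min\ell+1,\qquad d(c,c')\le d^\circ(c,c')+2. \tag{3}$$
We set $\ell(v_*)=\min\ell-1$.

The *block* of a white vertex $u$ consists of $u$ and its descendants up to and including the first white ones, with labels relative to $u$. Let $b_u$ be its number of vertices, and $k_u$ its number of white vertices other than $u$. Calling the latter the children of $u$ defines a plane tree $T$ on the white vertices.

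Under the Boltzmann law $\mathbb Q$ on mobiles, the blocks are i.i.d. A block has probability $\mathcal Z^{k-1}$ times the product of its face weights, where $\mathcal Z<\infty$ is the total weight of all mobiles. Regular criticality gives that **$k$ has mean $1$ and $b$ has an exponential moment** [St, Prop. 2.1]. The trivial one-vertex block has positive probability, so $\sigma^2=\operatorname{Var}k>0$.

Let $\mathbb P_n=\mathbb Q(\,\cdot\mid |T|=n)$. Since $\mathbb Q(|T|=n)\ge cn^{-3/2}$, this conditioning preserves w.o.p. statements. We work under $\mathbb P_n$, and use two transfer principles.

*Changing the root edge.* Given $(M,v_*)$, the number of choices for the marked edge is between $n$ and $|E(M)|$. Double counting therefore gives, for $F\ge0$,
$$\mathbb E\,F(M_n)\le\frac1{2n}\,\mathbb E_n\sum_{\vec e}F(M,\vec e), \tag{4}$$
where $\vec e$ runs over oriented edges. Since $|E(M)|\le\sum b_u$ has polynomially bounded second moment, w.o.p. statements about the unrooted map $M$ pass to $M_n$.

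*Changing the marked points.* Let $u_0$ be the root of $T$. Given $M$, the pair $(u_0,v_*)$ equals any given pair of distinct vertices with probability at least $1/((n+1)|E(M)|)$. So a w.o.p. statement about $(M,u_0,v_*)$ holds w.o.p. for all such pairs.

### 2.2 Estimates on the tree

A *step* is a block together with one of its $k$ children. Giving each step the probability of its block defines a probability law. The many-to-one identity says that the $\mathbb Q$-expected number of vertices in generation $h$ whose ancestral steps have a given property equals the probability that $h$ i.i.d. steps have it.

The label increment of a step is $O(b)$. By the reflection symmetry it is centred, even conditionally on $(k,b)$. Its variance $\varsigma^2$ is positive. Otherwise all maps of positive weight would have diameter at most one, which is impossible for large planar maps.

We use the following fact about a centred nondegenerate random walk of finite variance.

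**(RW)** For $r\ge1$, the walk visits $[0,r]$ more than $\lambda r^2$ times before becoming negative with probability at most $Ce^{-c\lambda}$.

Indeed, from any point of $[0,r]$ it becomes negative within $Cr^2$ steps with probability bounded below.

We also need two bounds on the minimal white label. For fixed $\delta>0$, large $n$ and $1\le r\le n$,
$$\mathbb Q(\min\ell<-r)\ge cr^{-2},\qquad \mathbb Q(\min\ell<-n^\delta r)\le\tfrac12r^{-2}. \tag{5}$$
For the first, the number of vertices in generation $\lceil Cr^2\rceil$ with label below $-r$ has mean at least $c$ and second moment $O(r^2)$. For the second, Kolmogorov's estimate bounds the probability of surviving $Cr^2$ generations by $\frac14r^{-2}$ when $C$ is large. The expected number of earlier vertices with label below $-n^\delta r$ is $O(n^{-A})$ for every $A$.

List $T$ in depth-first order as $u_0,\dots,u_{n-1}$, and identify $u_i$ with $i\in\mathbb Z/n\mathbb Z$. Let $W_i=\sum_{j<i}(k_{u_j}-1)$. Write $d_T$ for tree distance, and $d_\ell$ for $d_f$ with $f(i)=\ell(u_i)$. The comparison of $d_T$ with $W$ below follows [MM].

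**Lemma 4.**

(a) We have $b_u\prec1$ and $\sum_u(k_u-1)^2=\sigma^2n+O_\prec(n^{1/2})$. W.o.p., $\sum_u b_u^2\le Cn$.

(b) Fix a function $f$ of a step, with $|f|\le Cb^2$ and mean $\bar f$. Its sum along any ancestral path of length $h$ is $\bar fh+O_\prec(h^{1/2})$. In particular, $|\ell(i)-\ell(j)|\prec d_T(i,j)^{1/2}$.

(c) We have $d_T(i,j)\prec|i-j|^{1/2}$ and $d_T=2\sigma^{-2}d_W+O_\prec(n^{1/4})$.

(d) Every $d_T$-ball of radius $h\ge1$ has $O_\prec(h^2)$ vertices.

*Proof.* A centred sum of $h$ i.i.d. variables with all moments has $L^p$ norm $O_p(h^{1/2})$. Markov's inequality and a union bound give (a), and show that $W$ oscillates by $O_\prec(h^{1/2})$ on arcs of length $h$. With the many-to-one identity they give (b).

Passing from a vertex to its $j$-th child increases $W$ by $k-j$, which has mean $\sigma^2/2$ under the step law. Let $i<j$, and let $w$ be their last common ancestor. Then $\min_{[i,j]}W$ is within $k_w$ of $W_w$. By (b), with $h=d_T(w,i)$,
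$$W_i-W_w=\sigma^2h/2+O_\prec(h^{1/2}),$$
and likewise for $j$. Thus $d_W=\sigma^2d_T/2+O_\prec(d_T^{1/2})$. Together with the oscillation bound for $W$, this gives (c).

A ball of radius $h$ lies within the first $2h$ generations descending from some vertex $w$. These vertices have $0\le W-W_w\prec h$, and are visited before $W$ drops below $W_w$. Now (RW) gives (d). ∎

### 2.3 Estimates on the map

**Lemma 5.** We have $d\prec d_T$ and $d\prec1+d_\ell$ on $T$, and hence $d(i,j)\prec|i-j|^{1/4}$. There is a map $\phi:V(G)\to T$, equal to the identity on $T$, with $d(x,\phi(x))\prec1$ and fibres of size $O_\prec(1)$. Images of adjacent vertices are joined by at most three moves, each with $\min(d_T,d_\ell)\prec1$.

*Proof.* The faces of a block form a connected set of total degree $O_\prec(1)$, so $d\prec d_T$.

For a corner $c$, let $\pi(c)$ be the white vertex most recently discovered when the contour reaches $c$. Between discovering $u_i$ and $u_{i+1}$, the contour stays in the blocks of the $T$-path joining them. That path has length $O_\prec(1)$ by Lemma 4(c). So $\pi$ has fibres of size $O_\prec(1)$, and it moves corners by $O_\prec(1)$ in the mobile, in $G$, and in label. Since $\pi$ is onto and cyclically monotone,
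$$|d^\circ(c,c')-d_\ell(\pi c,\pi c')|\prec1 .$$
With (3), this gives $d\prec1+d_\ell$.

Let $\phi(x)$ be the image under $\pi$ of the first corner of $x$. For $v_*$, use a corner of minimal label. Two corners of one vertex have images at $d_T$-distance $O_\prec(1)$. Two corners joined by an edge, or both of minimal label, have $d^\circ\le1$. The last assertion follows. ∎

**Lemma 6.** We have $\operatorname{diam}G\prec n^{1/4}$, all vertex and face degrees are $O_\prec(1)$, and $|B(x,r)|\prec r^4$ for $r\ge1$. For $1\le r\le\operatorname{diam}G$, we have $|B(x,r)\cap V(M)|\succ r^4$.

*Proof.* The diameter bound and the lower bound follow from $d(i,j)\prec|i-j|^{1/4}$.

Fix integers $-n\le a\le0$ and $1\le r\le n$. Let $U=\{u\in T:\ell(u)\le a+r\}$, and let $U_j$ consist of the vertices of $U$ with exactly $j$ strict ancestors in $U$. Under $\mathbb Q$, the subtrees rooted on $U_j$ are conditionally independent copies of the whole tree. By (5),
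$$\mathbb Q\big(|U_j|>n^\delta r^2,\ \min\ell\ge a\big)\le e^{-cn^\delta}.$$
By the many-to-one identity and (RW), w.o.p. on $\{|T|=n,\ \min\ell\ge a\}$ the sets $U_j$ with $j>n^\delta r^2$ are empty. Take a union bound over $a,r,j$, and then set $a=\min\ell$. By (3), $|B_M(v_*,r)|\prec r^4$.

Changing the marked points extends this to all centres in $M$, and Lemma 5 extends it to $G$. Each edge at $x$ is emitted by a corner $c$ with $d(x,\pi c)\prec1$, so $\deg x\prec1$. Face degrees are at most $2\max b_u$. ∎

Consequently $G$ has the following *doubling property*. For $1\le t\le r$, a $t$-separated subset of a ball of radius $r$ has $O_\prec((r/t)^4)$ points. The ball is therefore covered by that many balls of radius $t$.

## 3. Coupling with the Brownian sphere

Let $e$ be a Brownian excursion of duration $n$, viewed on $\mathbb R/n\mathbb Z$. Given $e$, let $Z$ be a continuous centred Gaussian process with $\mathbb E[(Z_x-Z_y)^2\mid e]=d_e(x,y)$. Let $D(x,y)$ be the infimal cost of a finite chain from $x$ to $y$, where a move costs $0$ if $d_e=0$ and costs $d_Z$ otherwise.

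The quotient $(\mathbf S,D)$, with the image $\mu$ of Lebesgue measure, is the Brownian sphere of mass $n$ [LG2]. It is a geodesic space, and a continuous image of the real tree coded by $e$. We allow $e$ to be randomly rotated before $Z$ is sampled, which does not affect the law of $\mathbf S$.

By Kolmogorov's criterion, for $t\ge n^{-5}$ and $|x-y|\le t$ we have $d_e(x,y)\prec t^{1/2}$ and $D(x,y)\le d_Z(x,y)\prec t^{1/4}$. In the sphere of unit mass, $\sup_{x,r}\mu(B_D(x,r))/r^{4-\delta}$ has all moments for each $\delta\in(0,1]$ [LG1, Cor. 6.2]. Hence
$$\min(r^4,n)\prec\mu(B_D(x,r))\prec r^4\qquad(r\ge1/n). \tag{6}$$
In particular, $\mathbf S$ also has the doubling property.

**Lemma 7.** Let $N\le n$. Consider a sum of independent centred vectors in $\mathbb R^N$, each with coordinates bounded by $\tau$. Suppose its covariance $\Sigma$ is within $\Delta$, entrywise, of a covariance matrix $\Sigma'$. Then it can be coupled to a $\mathcal N(0,\Sigma')$ vector with error $O_\prec(N^4(\tau+\sqrt\Delta))$.

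*Proof.* Zaitsev's theorem [Z, Thm. 1.1], with Strassen's theorem, gives the following. If the summands have Euclidean norm at most $\tau'$, then for each $\lambda>0$ the sum can be coupled to $\mathcal N(0,\Sigma)$ so that the error exceeds $\lambda$ with probability at most $CN^3\exp(-\lambda/(CN^3\tau'))$. Take $\tau'=\sqrt N\tau$ and $\lambda=N^3\tau'\log^2n$.

Then generate both Gaussians from one standard Gaussian vector, and use the operator norm bound $\|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}\le\sqrt{N\Delta}$. ∎

Set
$$m=\lceil n^{1-1/800}\rceil,\qquad s=m^{1/4}.$$

**Proposition 8.** There are constants $c_1,c_2>0$ and a coupling in which
$$d_T(i,j)=c_1d_e(i,j)+O_\prec(s^2),\qquad \ell(i)=c_2(Z_i-Z_0)+O_\prec(s).$$

*Proof. Step 1: the tree.* Let $\xi_1,\dots,\xi_n$ be i.i.d. copies of $k-1$, conditioned to sum to $-1$. Give them independent uniform times $\tau_i\in[0,n]$. Let $\widetilde W$ be the bridge obtained by adding them in time order.

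The number of times before $t$ is $t+O_\prec(n^{1/2})$, so
$$\widetilde W_{\lfloor t\rfloor}=\sum_i\xi_i\big(\mathbf 1_{\tau_i\le t}-t/n\big)+O_\prec(n^{1/4}).$$
Given the $\xi_i$, the summands are independent and centred. The covariance of the sum is $\frac1n\sum\xi_i^2$ times that of a Brownian bridge of duration $n$.

Apply Lemma 7 at $N=\lceil n^{1/20}\rceil$ equally spaced times, with $\tau\prec1$ and $\Delta\prec n^{1/2}$. Between these times, both processes oscillate by $O_\prec((n/N)^{1/2})$. So $\widetilde W$ is uniformly within $O_\prec(n^{1/2-1/40})$ of $\sigma$ times a Brownian bridge.

Subtract from each process its minimum, and rotate both to start at the first minimum of $\widetilde W$. By the cycle lemma, the first becomes, up to an error of $1$, the path $W$ of a tree $T^0$ distributed as $T$. By Vervaat's theorem, the second becomes $\sigma e$ for a rotated excursion $e$. Lemma 4(c) gives
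$$d_{T^0}=c_1d_e+O_\prec(n^{1/2-1/40}),\qquad c_1=2/\sigma. \tag{7}$$
Attach block sizes $b_u$ to $T^0$ according to their conditional law.

*Step 2: the labels.* Label increments need not be centred given the plane tree, so we use the symmetrization idea of [AA]. Mark $N=\lceil n^{1/400}\rceil$ independent uniform vertices of $T^0$. List them in depth-first order as $v_1,\dots,v_N$, with ranks $i_1,\dots,i_N$. Let $U$ be the set of vertices having exactly one child whose subtree contains a mark.

Independently and uniformly permute the children of each vertex of $U$, and call the result $T$. This operation preserves the law of the marked tree with its block sizes. It also preserves the order of the marks and their tree distances. Now sample the labelled blocks independently given the pairs $(k_u,b_u)$. The resulting mobile has law $\mathbb P_n$.

Condition on $T^0$, the block sizes, the marks and $e$. The vector $(\ell(v_j))_j$ is a sum of independent contributions, one from each strict ancestor of a mark, with coordinates $O_\prec(1)$. Fewer than $N$ of these ancestors lie outside $U$. We discard them, at a cost $O_\prec(N)$.

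A vertex $u\in U$ contributes the increment to a uniformly chosen child. This increment is centred, and its variance is a function of $(k_u,b_u)$ with mean $\varsigma^2$ under the step law. By Lemma 4(b), the $(j,l)$ covariance is
$$\frac{\varsigma^2}2\big(d_{T^0}(0,i_j)+d_{T^0}(0,i_l)-d_{T^0}(i_j,i_l)\big)+O_\prec(n^{1/4}).$$
Put $c_2=\varsigma\sqrt{c_1}$. By (7), this is within $O_\prec(n^{1/2-1/40})$ of the covariance of $(c_2(Z_{i_j}-Z_0))_j$. Lemma 7 couples the two vectors with error $O_\prec(N^4n^{1/4-1/80})$, which is $O_\prec(s)$. Sample the rest of $Z$ from its conditional law.

In both trees the ranks of the marks are uniform order statistics. So in both, $v_j$ has rank $jn/N+O_\prec(nN^{-1/2})=jn/N+O_\prec(m)$. The continuity bounds for $d_T,\ell,d_e,Z$ now extend the estimates from the marks to all indices. ∎

**Proposition 9.** In this coupling, for all $x,y\in V(G)$,
$$D(\phi x,\phi y)\prec s+d(x,y),\qquad d(x,y)\prec s+D(\phi x,\phi y).$$

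*Proof.* Extend $d,d_T,d_\ell$ to real times by rounding down. Then $d_T=c_1d_e+O_\prec(s^2)$ and $d_\ell=c_2d_Z+O_\prec(s)$.

Divide the circle into *cells* of length $m$, one of which may be shorter. Cells have diameter $O_\prec(s)$ for $d$ and $D$, and $O_\prec(s^2)$ for $d_T$. By Lemma 4(d), Lemma 6 and (6), a ball of the corresponding radius in any of these three metrics meets only $O_\prec(1)$ cells.

We use an elementary chain principle. If a sequence has moves of length at most $K$ and is covered by $N$ sets of diameter at most $K$, then its ends are within $2NK$ of each other. The same bound holds for the diameter of a connected set so covered.

First,
$$d_T(i,j)\prec s^2\ \text{ or }\ d_\ell(i,j)\prec s\quad\Longrightarrow\quad d(i,j)+D(i,j)\prec s. \tag{8}$$
In the second case this follows from Lemma 5 and $D\le d_Z$. In the first case, the $T$-path from $i$ to $j$ meets $O_\prec(1)$ cells, which bounds $d$. The segment from $i$ to $j$ in the real tree also meets $O_\prec(1)$ cells. Its image in $\mathbf S$ is connected, which bounds $D$.

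Suppose $d(x,y)\le s$. The image under $\phi$ of a geodesic from $x$ to $y$ meets $O_\prec(1)$ cells. By Lemma 5 and (8), its moves have $D$-length $O_\prec(s)$. Hence $D(\phi x,\phi y)\prec s$.

Suppose two times are at $D$-distance at most $s$. A chain between them of cost at most $2s$ stays in a $D$-ball of radius $2s$, so it meets $O_\prec(1)$ cells. Each move has $d_e=0$ or $d_Z\le2s$, and so has $d$-length $O_\prec(s)$ by (8). Hence the two times are at $d$-distance $O_\prec(s)$.

For larger distances, subdivide a geodesic. ∎

## 4. Cut-off functions on the Brownian sphere

**Proposition 10.** For all $x\in\mathbf S$ and $r\ge1$, one can choose $g:\mathbf S\to[0,1]$, equal to $1$ on $B_D(x,r)$ and to $0$ off $B_D(x,2r)$, such that
$$\sum_{y\in\mathcal N}\operatorname{osc}(g,B_D(y,t))^2\prec1 \tag{9}$$
uniformly in $x$, $r$, $t\ge1$ and $t$-separated sets $\mathcal N\subset\mathbf S$.

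The proof compares Euclidean areas and diameters of metric balls, an idea from [GMS]. A related continuum result is that $\mathbf S$ has conformal dimension two [MT].

We use the following published facts. Let $\gamma=\sqrt{8/3}$. Let $h$ be a whole-plane Gaussian free field with mean zero on the unit circle, and let $\mu_h,D_h$ be its LQG measure and metric.

**(F1)** [MS, AHS, GM2] Put
$$\Phi=h-\gamma\log|z|-\gamma\log|z-1|+\tfrac\gamma2\log^+|z|,$$
and weight the law of $h$ by $\mu_\Phi(\mathbb C)^{-1/2}$. Add a constant to $\Phi$ to make the total mass $n$. Then $(\mathbb C\cup\{\infty\},D_\Phi,\mu_\Phi)$ has the law of $(\mathbf S,D,\mu)$, up to a deterministic factor in the metric. The metric induces the usual topology, and the law of the embedded space is invariant under $z\mapsto1/z$.

**(F2)** [GM2] The internal metric of $D_h$ on an open set is determined by $h$ on that set. Adding a continuous function $f$ multiplies the length element by $e^{f/\sqrt6}$. Up to a random multiplicative constant, the law of $D_h$ is invariant under translations and dilations.

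**(F3)** [GM3, Lemma 3.1] Consider $J$ consecutive scales $t=8^{-j}$ and, for each, an event determined by $h$ modulo constants on $\{t<|w-z|<4t\}$. For every $a>0$, if each event has probability close enough to $1$, then at least half of them occur except with probability $O(e^{-aJ})$.

**(F4)** [BP, Ch. 3] For $|z|\le3$, $t\le1$ and $0<p<3/2$, the $p$-th moment of $\mu_h(\{|w-z|\le t\})$ is $O(t^{(10p-4p^2)/3})$. The mass of a fixed disc has all negative moments.

Identify $\mathbf S$ with the round sphere by (F1), and write $\mathbb B(p,\varrho)$ for spherical discs. The *width* of an annulus is the $D$-distance between its two boundary circles.

**Lemma 11.**

(a) Fix $\beta>0$ and $\delta\in(0,1)$. W.o.p., every disc $\mathbb B(p,\varrho)$ with $n^{-\beta}\le\varrho\le1$ contains a closed annulus that surrounds $\mathbb B(p,n^{-\delta}\varrho)$, has spherical area at least $(n^{-\delta}\varrho)^2$, and has $D$-diameter at most $n^\delta$ times its width.

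(b) For every $A$ there is $\beta$ such that, with probability $1-O(n^{-A})$, every disc of radius $n^{1-\beta}$ has $\mu$-mass at most $1/n$.

*Proof.* By (F4), the weight in (F1) is square integrable, so we may estimate probabilities without it. By the inversion symmetry, it suffices to treat centres in the unit disc.

(a) Consider the annulus $\{2t\le|w-z|\le3t\}$. Call $t$ *good for $z$* if its diameter, in the internal $D_h$-metric of $\{t<|w-z|<4t\}$, is at most $\log n$ times its $D_h$-width. By (F2), this event is of the type in (F3). Its probability does not depend on $z$ or $t$, and tends to $1$.

Take a union bound over $z$ in a grid of mesh $n^{-\beta-2}$ and over dyadic $\varrho$. W.o.p., for all of them, at least $c\delta\log n$ scales in $[Cn^{-\delta}\varrho,\varrho/C]$ are good for $z$. For each $z$, the function $\Phi-h$ has bounded oscillation on $\{t<|w-z|<4t\}$ at all but boundedly many scales. Any remaining good scale gives the required annulus, by (F2).

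(b) Use (F4) with $p=5/4$, where the exponent is $25/12>2$, and a union bound. This shows that all discs of radius $\varepsilon$ centred in $\{|z|\le2\}$ have $\mu_h$-mass at most $\varepsilon^c$, except with probability $O(\varepsilon^c)$.

Near $0$ and $1$, the density $d\mu_\Phi/d\mu_h$ grows like the distance to the power $-8/3$. Use (F4) with $p=1/4$ and sum over dyadic annuli. The $\mu_\Phi$-mass within distance $t$ of these two points then has $\frac14$-moment $O(t^{1/12})$. Elsewhere the density is $O(t^{-8/3})$.

Take $t$ to be a small power of $\varepsilon$, and use the negative moments of $\mu_\Phi(\mathbb C)$. Then, except with probability $O(\varepsilon^{c'})$, every $\varepsilon$-disc carries at most a fraction $\varepsilon^{c'}$ of the total mass. This implies (b). ∎

*Proof of Proposition 10.* Fix $A$ and a small $\delta>0$. Take $\beta$ from Lemma 11(b), and apply part (a) with $\beta+3$. It suffices to bound (9) by $O_\prec(n^{C\delta})$ on these events, with $C$ absolute. A *bump* is a function
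$$\chi_{z,\varrho}=\min\big(1,(2-\operatorname{dist}_{\rm sph}(\cdot,z)/\varrho)_+\big),\qquad n^{-\beta}/20\le\varrho\le1.$$

*Step 1: each bump satisfies (9) with bound $O_\prec(n^{6\delta})$.* Let $y\in\mathcal N$, and suppose $B_D(y,t)$ meets $\mathbb B(z,2\varrho)$ at a point $p$. Let $\theta_y$ be the minimum of $\varrho$ and the spherical diameter of $B_D(y,t)$. The bump oscillates by at most $\theta_y/\varrho$ on this ball. Since $|\mathcal N|\prec n$, the terms with $\theta_y<n^{-\beta-2}$ contribute at most $1$.

For each other $y$, take the annulus of Lemma 11(a) in $\mathbb B(p,\theta_y/10)$. The connected set $B_D(y,t)$ crosses it, so its width is at most $2t$. The annulus therefore lies in $B_D(y,3n^\delta t)\cap\mathbb B(z,3\varrho)$. By doubling, these annuli overlap at most $O_\prec(n^{4\delta})$ times. Comparing areas gives $\sum\theta_y^2\prec n^{6\delta}\varrho^2$, as required.

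*Step 2: few bumps detect every crossing.* A curve from $B_D(x,r)$ to $B_D(x,2r)^c$ has an initial part $\Gamma\subset B_D(x,2r)$ of $D$-diameter at least $r$. Let $p$ be its starting point, $\theta$ its spherical diameter, and $\theta'=\max(\theta,n^{-\beta})$.

We claim that $\mathbb B(p,4n^\delta\theta')$ contains a $D$-ball of radius $r/(4n^\delta)$ centred on $\Gamma$. This is trivial if $n^\delta\theta'>1$. Otherwise, take the annulus of Lemma 11(a) in $\mathbb B(p,n^\delta\theta')$, which surrounds $\Gamma$. If its width exceeds $r/(4n^\delta)$, any centre on $\Gamma$ works. If not, its $D$-diameter is at most $r/4$. Then some point of $\Gamma$ is farther than $r/4$ from the annulus, and that point works.

By the claim and (6),
$$\mu\big(\mathbb B(p,4n^\delta\theta')\cap B_D(x,3r)\big)\succ n^{-4\delta}r^4. \tag{10}$$
Lemma 11(b) now forces $\theta>n^{-\beta}$.

For each dyadic $\varrho$, consider the curves with $10\varrho\le\theta<20\varrho$. Choose a maximal set of their starting points $z$ that is $\varrho$-separated in the spherical metric. The corresponding discs in (10) overlap $O(n^{2\delta})$ times, and $\mu(B_D(x,3r))\prec r^4$. So there are $O_\prec(n^{6\delta})$ chosen points. Each curve considered starts in some $\mathbb B(z,\varrho)$ and leaves $\mathbb B(z,2\varrho)$.

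There are $O(\log n)$ scales. We obtain a family $\mathcal F$ of $O_\prec(n^{6\delta})$ bumps such that, on every crossing curve, some member has oscillation $1$.

*Step 3.* Define
$$g(y)=\min\Big(1,\ \inf_\Gamma\sum_{\chi\in\mathcal F}\operatorname{osc}(\chi,\Gamma)\Big),$$
where $\Gamma$ ranges over curves from $y$ to $B_D(x,2r)^c$. This function has the required values. Since $D$-balls are path connected, concatenating curves gives $\operatorname{osc}(g,U)\le\sum_{\chi\in\mathcal F}\operatorname{osc}(\chi,U)$ for each $D$-ball $U$. Cauchy–Schwarz and Step 1 finish the proof. ∎

## 5. The capacity bound

Let $\mathcal E(f)=\sum_{xy\in E(G)}(f(x)-f(y))^2$. For $U\subset U'$, let $\mathcal C(U,U')$ be the least energy of a function equal to $1$ on $U$ and $0$ off $U'$. It equals $1/R(U\leftrightarrow U'^c)$. Taking maxima of functions shows that $\mathcal C(\bigcup U_i,\bigcup U_i')\le\sum\mathcal C(U_i,U_i')$. Define
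$$\operatorname{cap}(x,r)=\mathcal C(B(x,r),B(x,2r)),\qquad\Lambda(G)=\max_{x,\ r\ge0}\operatorname{cap}(x,r).$$
The goal of this section is to prove $\Lambda(G)\prec1$.

**Lemma 12 (gluing).** Suppose the balls $B(y_i,t_i)$, with $t_i\ge0$, cover $V(G)$. Suppose $g=1$ on $U$, and $g=0$ on every $B(y_i,2t_i)$ that is not contained in $U'$. Then
$$\mathcal C(U,U')\le\sum_i\operatorname{cap}(y_i,t_i)\,\operatorname{osc}\big(g,B(y_i,2t_i+1)\big)^2.$$

*Proof.* Let $\omega_i$ be the $i$-th oscillation, and let $\varphi_i$ attain $\operatorname{cap}(y_i,t_i)$. Give each edge the length $w=\max_i\omega_i|\nabla\varphi_i|$.

Split a path from $U$ to $U'^c$ into successive segments. Each starts in some $B(y_i,t_i)$ and ends on first leaving $B(y_i,2t_i)$. A completed segment has length at least $\omega_i$, which bounds the change of $g$ along it. The final, uncompleted segment lies in a ball $B(y_i,2t_i)$ that meets $U'^c$, so $g$ vanishes on it.

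The path therefore has length at least $1$. The function $\min(1,\operatorname{dist}_w(\cdot,U'^c))$ is admissible and has energy at most $\sum w^2$. ∎

### 5.1 Pieces

Let $v$ be a descendant of $u$ in $T$, possibly $u$ itself. The *piece* $P=P(u,v)$ is the mobile descending from $u$, with all strict descendants of $v$ removed. It encodes maps $G_P$ and $M_P$ of its own.

The corners of $P$ form two intervals of the full contour, one from $u$ to $v$ and one from $v$ back to $u$. Call a corner a *record* if its label is minimal between itself and one end of its interval. Let $\partial P$ be the set of vertices with a record corner; it contains $u$ and $v$. Pieces have three properties.

**(P1) The boundary is one-dimensional.** The set $\partial P$ is a union of four sets, one for each end of each interval. Within each set, distances in both $G$ and $G_P$ are at most the label difference plus $2$. This is immediate from (3).

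**(P2) Away from the boundary, $G$ and $G_P$ agree.** A labelled vertex of $P\setminus\partial P$ has the same incident edges in both maps.

Indeed, each of its corners has a strictly smaller label both before and after it in its interval. The later one forces the edge it emits to end in that interval. The earlier one forces every edge it receives to start there.

**(P3) Pieces behave like smaller copies of the model.** For any set $\mathcal B$ of mobiles with $p$ white vertices,
$$\mathbb E_n\#\{(u,v):P(u,v)\in\mathcal B\}\le Cnp\,\mathbb P_p(\mathcal B).$$

To see this, fix the two parts of the mobile outside the piece. The pair $(P,v)$ then ranges over all mobiles of size $p$ with a marked trivial block, with weight proportional to $\mathbb P_p$. If $L$ counts trivial blocks, the fraction of this weight in $\mathcal B$ is $\mathbb E_p[L\mathbf 1_{\mathcal B}]/\mathbb E_pL$. We have $L\le p$. Also $\mathbb E_pL\ge c$, since a leaf of $T$ has a trivial block with fixed positive probability. Finally, each $v$ has at most one ancestor $u$ giving a piece of size $p$.

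**The partition at size $m$.** Let $J$ consist of the vertices $u_0,u_m,u_{2m},\dots$ and the last common ancestors of consecutive ones. Then $|J|\le2\lceil n/m\rceil$, and $J$ is closed under taking last common ancestors. Delete the edges of $T$ from vertices of $J$ to their children.

Each component contains at most one vertex of $J$. Otherwise the last common ancestor of two such vertices would lie in $J$ and still have children in the component. Thus each component is the white vertex set of a piece $P(u,v)$, where $v$ is its vertex in $J$, or any leaf if there is none. Each component is a union of two depth-first intervals of length at most $m$.

### 5.2 The self-improvement

**Proposition 13.** Let $\alpha>0$. If $\Lambda(G)\prec n^\alpha$, then $\Lambda(G)\prec m^\alpha$, where $m=\lceil n^{1-1/800}\rceil$.

*Proof.* Use the partition at size $m$. Pieces with at most $n^\delta$ white vertices have $\Lambda(G_P)\le|E(G_P)|\prec n^\delta$. To larger pieces apply the hypothesis and (P3). Since $\delta$ is arbitrary,
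$$\max_P\Lambda(G_P)\prec m^\alpha. \tag{11}$$

*The seams.* Let $Y$ consist of all the boundaries $\partial P$ and all vertices of $G$ in no piece. The latter are $v_*$ and the flags in the blocks of the vertices $v$, and each is within $O_\prec(1)$ of some $\partial P$.

A ball of radius $O_\prec(s)$ meets only $O_\prec(1)$ pieces. Indeed, pieces have diameter $O_\prec(s)$, and all but one are rooted at a child of a vertex of $J$. The last common ancestor of $u_{jm}$ and $u_{(j+1)m}$ has a child with index in $(jm,(j+1)m]$. So the relevant vertices of $J$ come from $O_\prec(1)$ cells, and each has $O_\prec(1)$ children.

Labels vary by $O(r)$ on a ball of radius $O(r)$. Hence (P1) and doubling give, for $1\le t\le r\le s$:
$$Y\cap B(x,4r)\text{ is covered by }O_\prec(r/t)\text{ balls of radius }t. \tag{12}$$

*Radii $r\le s$.* If $r<1$, then $\operatorname{cap}(x,r)\le\deg x\prec1$. So let $1\le r\le s$. Let $g$ be a $(2/r)$-Lipschitz function equal to $1$ on $B(x,r)$ and to $0$ off $B(x,3r/2)$.

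Let $t(y)$ be the largest element of $\{0,1,2,4,\dots\}$ not exceeding $\min(r,d(y,Y))/10$. For each $t$, choose a maximal $t$-separated subset of $\{y:t(y)=t\}$. The resulting balls $B(y,t)$ cover $G$. Since $t\le r/10$, Lemma 12 applies with $U=B(x,r)$ and $U'=B(x,2r)$. Only centres in $B(x,3r)$ contribute.

For $t\ge1$, the ball $B(y,2t)$ avoids $Y$, so (P2) and (11) give $\operatorname{cap}(y,t)\prec m^\alpha$. For $t=0$ the same bound follows from the degree bound.

Put $\bar t=\max(t,1)$. There are $O_\prec(r/\bar t)$ contributing centres of radius $t$. If $20\bar t>r$, this follows from doubling. Otherwise these centres are within $20\bar t$ of $Y$, and it follows from (12) and doubling. The oscillation of $g$ at each is $O(\bar t/r)$. Therefore
$$\operatorname{cap}(x,r)\prec\sum_t\frac r{\bar t}\Big(\frac{\bar t}r\Big)^2m^\alpha\prec m^\alpha\qquad(r\le s). \tag{13}$$

*Radii $r>s$.* Let $K=n^\delta$, so that w.o.p. both inequalities of Proposition 9 hold with the factor $K$. If $r\le K^3s$, cover $B(x,r)$ by $O_\prec(K^{12})$ balls of radius $s/2$ centred in it. Then (13) gives $\operatorname{cap}(x,r)\prec K^{12}m^\alpha$.

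Otherwise put $r'=r/K^3\ge s$ and fix a vertex $y$. Take the function $g$ of Proposition 10 with centre $\phi(y)$ and radius $2Kr'$. Then $g\circ\phi$ equals $1$ on $B(y,r')$. It vanishes off $B(y,5K^2r')$, which lies in $B(y,r/2)$.

Apply Lemma 12 to $g\circ\phi$, using a maximal $s$-separated set $\{y_i\}$ and radii $t_i=s$. With (13), we get
$$\mathcal C(B(y,r'),B(y,r))\prec m^\alpha\sum_i\operatorname{osc}\big(g,B_D(\phi y_i,4Ks)\big)^2.$$
If $D(\phi y_i,\phi y_j)\le4Ks$, then $d(y_i,y_j)\le5K^2s$. By doubling, the points $\phi y_i$ can therefore be split into $O_\prec(K^8)$ families, each $4Ks$-separated. So (9) bounds the last sum by $O_\prec(K^8)$.

Cover $B(x,r)$ by $O_\prec(K^{12})$ balls $B(y,r')$ centred in it. This gives $\operatorname{cap}(x,r)\prec K^{20}m^\alpha$, and $\delta$ was arbitrary. ∎

Trivially $\Lambda(G)\le|E(G)|\prec n$. Applying Proposition 13 a fixed number $j$ of times gives the exponent $(1-1/800)^j$. Since $j$ is arbitrary,
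$$\Lambda(G)\prec1. \tag{14}$$

## 6. The resistance upper bound

Capacity bounds alone do not bound resistances from above, as trees show. We must also exclude long chains of bottlenecks.

Let $K\prec1$ be an integer that bounds all face degrees and the $d$-lengths of all edges of $T$. Fix a geodesic $\Gamma$ from $u_0$ to $v_*$. Call $z\in\Gamma$ a *$t$-neck* if every path from $u_0$ to $v_*$ meets $B(z,t)$.

**Lemma 14.** For integers $t\ge K$, the $t$-necks are covered by $O_\prec(1)$ balls of radius $t$.

*Proof.* We may assume $t\le\operatorname{diam}G$. For $a\ge1$, let $L_a$ be the set of white vertices with label at most $-a$ whose strict ancestors in $T$ all have labels above $-a$. Under $\mathbb Q$, the subtrees rooted on $L_a$ are independent copies of the whole tree, given the rest.

*A neck makes $L_a$ small.* Necks within distance $6t$ of $u_0$ are covered by $O(1)$ balls. For any other neck $z$, define $a$ by $\ell(z)=-a-5t$. Then $L_a\ne\emptyset$. Call $w\in L_a$ *deep* if it has a white descendant $w'$ with $\ell(w')<\ell(w)-8t$.

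For a deep $w$, follow the $T$-path from $u_0$ to $w'$, replacing each edge by a $G$-path of length at most $K$. Then follow a geodesic to $v_*$. The whole path meets $B(z,t)$. The final geodesic does not, because its labels are below $\ell(z)-3t$. So some vertex $w''$ of the $T$-path lies in $B(z,2t)$.

The vertex $w$ and its ancestors have labels at least $\ell(z)+4t$. Thus $w''$ descends from $w$, and $\ell(w)-\ell(w'')\ge2t$. By Lemma 4(b), $d_T(w,w'')\succ t^2$.

Different deep vertices have disjoint subtrees. By Lemma 4(c), their vertices $w''$ therefore have indices at mutual distances $\succ t^4$. By Lemmas 5 and 6, the ball $B(z,2t)$ meets only $O_\prec(1)$ arcs in a partition of the circle into arcs of length $t^4$. So there are $O_\prec(1)$ deep vertices.

On the other hand, by (5), under $\mathbb Q$ the vertices of $L_a$ are independently deep with probability at least $c/t^2$. Chernoff's bound and a union bound over $a,t$ show that $|L_a|\prec t^2(1+\#\{\text{deep vertices}\})$. Hence $0<|L_a|\prec t^2$ at each such neck.

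*Few levels have $L_a$ small.* Fix $\delta>0$ and an integer $1\le h\le n$. Let $a_1$ be the first level with $0<|L_a|\le h^2$, and let $a_{j+1}$ be the first such level beyond $a_j+2n^\delta h$.

Condition on the tree explored up to $L_{a_j}$. By (5), with probability at least $1/2$, no label in a subtree rooted on $L_{a_j}$ is more than $n^\delta h$ below the label of its root. In that case $a_{j+1}=\infty$, unless an increment already explored exceeds $n^\delta$. Hence
$$\mathbb Q\big(a_{j+1}<\infty,\text{ all label increments have size at most }n^\delta\big)\le2^{-j}.$$
So w.o.p. all these levels lie in at most $n^\delta$ intervals of length $2n^\delta h$. Take $h=\lceil n^\delta t\rceil$. Since labels parametrize $\Gamma$ by length, the lemma follows. ∎

**Proposition 15.** In $G$, we have $R(u_0\leftrightarrow v_*)\prec1$.

*Proof.* We construct edge weights $w\ge0$ with $\sum w^2\prec1$ such that every edge cut separating $u_0$ from $v_*$ has weight at least $1$. The max-flow min-cut theorem then gives a unit flow bounded by $w$, and Thomson's principle gives the result.

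Let $E_0$ be the set of edges incident to $K$-necks. By Lemmas 6 and 14, $|E_0|\prec1$. For each $t=2^jK\le2\operatorname{diam}G$ with $j\ge1$, cover the $t$-necks by $O_\prec(1)$ balls $B(y,t/10)$. Let $\mathcal F$ be the collection of functions attaining these capacities $\operatorname{cap}(y,t/10)$. Then $|\mathcal F|\prec1$. For an edge $\epsilon$, set
$$w(\epsilon)=\mathbf 1_{E_0}(\epsilon)+\sum_{\varphi\in\mathcal F}\ \sum_{\text{faces }f\ni\epsilon}\operatorname{osc}(\varphi,f).$$
Since $\operatorname{osc}(\varphi,f)^2\le K\sum_{\epsilon\in f}|\nabla\varphi(\epsilon)|^2$, the bound (14) gives $\sum w^2\prec1$.

Let $\Pi$ be a minimal cut. Let $t=2^jK$, with $j\ge0$ minimal, bound the diameter of its set of endpoints. The cut contains an edge of $\Gamma$, and an endpoint $z$ of that edge is a $t$-neck. If $j=0$, this edge lies in $E_0$.

If $j\ge1$, the diameter exceeds $t/2$. So some $\varphi\in\mathcal F$ equals $1$ at $z$ and $0$ at another endpoint of $\Pi$. By planarity, $\Pi$ is dual to a cycle. The faces along that cycle form a connected set containing both points, so the oscillations of $\varphi$ on them sum to at least $1$. Thus $\Pi$ has weight at least $1$. ∎

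*Proof of Theorem 2.* Recall that $G$ is $M$ with some edges subdivided once. The volume bounds follow from Lemma 6.

Restricting a function from $G$ to $M$ at most doubles its energy. Cover $B_M(x,r)$ by $O_\prec(1)$ balls $B(y,r/2)$ of $G$ centred in it. Since $B(y,r)\cap V(M)\subset B_M(x,2r)$, the bound (14) gives the annulus estimate.

Proposition 15 gives $R_M(u_0\leftrightarrow v_*)\prec1$, and changing the marked points extends this to all pairs. Finally, (4) transfers all three statements to $M_n$. ∎

*Proof of Corollary 3.* We use standard facts from [LP, Ch. 10–12]. The commute time identity gives $t_{\rm hit}\prec n$. The relaxation and mixing times of the lazy walk are $O(t_{\rm hit})$, and the cover time is $O(t_{\rm hit}\log n)$. The eigentime identity gives $j/\lambda_j\le\sum_i1/\lambda_i\le t_{\rm hit}$, so $\lambda_j\succ j/n$.

Conversely, let $j\le n^{1-\delta}$ and $r=(n^{1-\delta}/j)^{1/4}$. By the volume bound, w.o.p. there are $j+1$ points at mutual distances greater than $6r$. Their cut-off functions have disjoint, nonadjacent supports, energies $O_\prec(1)$, and squared norms $\succ r^4$. The min–max principle gives $\lambda_j\prec n^\delta j/n$. For larger $j$, use $\lambda_j\le2$.

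In particular, the relaxation time is $\succ n$. This bounds the other times from below. ∎

## 7. The infinite map

Fix $\varepsilon\in(0,1)$ and a large integer $r$. Call a vertex $x$ of a map *$r$-regular* if, in that map,
$$r^{4-\varepsilon}\le\operatorname{vol}(x,r)\le r^{4+\varepsilon},\qquad r^{-\varepsilon}\le R\big(B(x,r)\leftrightarrow B(x,2r)^c\big)\le R\big(x\leftrightarrow B(x,2r)^c\big)\le r^\varepsilon.$$
This property depends only on $B(x,2r)$ and its incident edges.

**Lemma 16.** The root of $M_\infty$ is $r$-regular with probability $1-O(r^{-5/2})$.

*Proof.* We keep $r$ fixed and let $n\to\infty$. Use the partition of §5.1, now at size $m=r^{40}$, and put $\delta=\varepsilon/100$. By Cauchy–Schwarz and Lemma 4(a), w.o.p. the number of pieces is at most
$$1+\sum_{v\in J}k_v\le Cnm^{-1/2}.$$

Call a piece *good* if it has at least $r$ white vertices and satisfies the following:

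- $M_P$ obeys the bounds of Theorem 2, with $m^{\pm\delta}$ in place of $n^{\pm\delta}$;
- $\operatorname{diam}G_P\le m^{1/4+\delta}$, and balls of radius $t\ge1$ in $G_P$ have at most $m^\delta t^4$ vertices;
- each block has $G_P$-diameter at most $r$.

For $r\le p\le2m$, a $\mathbb P_p$-mobile is good except with probability $O(r^{-A})$, for every $A$. By (P3), pieces of these sizes that are not good contain $O(nr^{-5})$ white vertices in expectation. Pieces of size less than $r$ contain at most $Cnrm^{-1/2}$ white vertices.

In a good piece, (P1) covers $\partial P$ by $O(m^{1/4+\delta})$ balls of radius $2$. So $O(m^{1/4+2\delta}r^4)$ vertices lie within $G_P$-distance $8r$ of $\partial P$.

Let $H$ be the set of white vertices that are outside good pieces, or within $8r$ of the boundary of their piece. Since $m^{-1/4+2\delta}r^4\le r^{-5}$, we obtain
$$\limsup_{n\to\infty}\ \mathbb E_n|H|/n\le Cr^{-5}.$$

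Let $x$ be a white vertex of a good piece, at distance more than $6r$ from $\partial P$. The root of the piece lies outside $B_{M_P}(x,2r)$. So the bounds of Theorem 2 show that $x$ is $r$-regular in $M_P$. By (P2), it is $r$-regular in $M$.

Edges of $G$ correspond to corners, and hence to edges of the mobile. So each edge of $M$ can be charged to a block, with at most $b_u$ edges charged to the block of $u$. If $u\notin H$, the endpoints of these edges are within distance $r+1$ of $u$, and so are $r$-regular. The number of oriented edges with an irregular origin is therefore at most
$$2\sum_{u\in H}b_u\le2\Big(|H|\sum_ub_u^2\Big)^{1/2}.$$
By Lemma 4(a) and the moment bounds on blocks, $\mathbb E_n\sum b_u^2\le Cn$. Cauchy–Schwarz and (4) now bound the probability that the root of $M_n$ is irregular by $Cr^{-5/2}+o(1)$. Local convergence completes the proof. ∎

*Proof of Theorem 1.* By Lemma 16 and Borel–Cantelli, for every $\varepsilon$ the root is almost surely $r$-regular for all large $r$. This proves (1).

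The law of $M_n$ is invariant under reversing the root edge, and under re-rooting at a uniform edge leaving the root vertex. Both invariances pass to $M_\infty$. So $(M_\infty,\rho)$ is a reversible random network, and $\mathbb E[1/\deg\rho]\le1$.

Lee's theorem [L1, Thm. 1.1] applies to such networks. Suppose that almost surely $\operatorname{vol}(\rho,r)=r^{d_f+o(1)}$ and, for each $\delta>0$ and all large $r$,
$$r^{\zeta-\delta}\le R\big(B(\rho,r^{1-\delta})\leftrightarrow B(\rho,r)^c\big)\le R\big(\rho\leftrightarrow B(\rho,r)^c\big)\le r^{\zeta+\delta}.$$
Put $d_w=d_f+\zeta$. The theorem states that, almost surely, the exit time of $B(\rho,r)$ is $r^{d_w+o(1)}$, the maximal displacement is $t^{1/d_w+o(1)}$, and $p_{2t}(\rho,\rho)=t^{-d_f/d_w+o(1)}$. By (1), its hypotheses hold with $d_f=4$ and $\zeta=0$. This gives (2) and the exit time.

Finally, reversibility and Cauchy–Schwarz give
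$$\mathbb P\big(X_t\in B(\rho,r)\mid M_\infty\big)^2\le p_{2t}(\rho,\rho)\operatorname{vol}(\rho,r).$$
For $r=t^{1/4-\delta}$ the right side tends to $0$ almost surely. Together with (2), this proves the last assertion. ∎
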